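\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.5cm]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{hyp}{Hypothesis}
\numberwithin{equation}{section}
\newtheorem{lem}{Lemma}[section]
\newtheorem{cor}[lem]{Corollary}
\newtheorem{defn}[lem]{Definition}
\newtheorem{rem}[lem]{Remark}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\ad}{ad}
\newcommand{\la}{\lambda}
\newcommand{\ud}{\mathrm{d}}
\newcommand{\fg}{\mathfrak{g}}
\newcommand{\fp}{\mathfrak{p}}
\newcommand{\hH}{\mathcal{H}}
\newcommand{\eE}{\mathcal{E}}
\newcommand{\fF}{\mathcal{F}}
\newcommand{\sS}{\mathcal{S}}
\newcommand{\wW}{\mathcal{W}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\ip}[2]{\langle #1,#2\rangle}

\title[Dissipation time of homogeneous flows]{The dissipation time and the cutoff phenomenon for homogeneous flows with small diffusivity}
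\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper determines the dissipation time of every homogeneous flow $x\mapsto xe^{tX}$ on a compact irreducible quotient of a semisimple Lie group without compact factors. Let $d^\nu(t)$ be the norm, on square integrable functions of mean zero, of the associated advection-diffusion semigroup with diffusivity $\nu$. For any uniformly elliptic diffusion in divergence form with bounded measurable coefficients, we show that $1-d^\nu(t)$ is comparable to $\min\{1,\nu\int_0^t\|\Ad e^{sX}\|\,\ud s\}$, uniformly in $t$ and $\nu$.

If the Lyapunov exponents vanish, the dissipation time is therefore of order $\nu^{-1/\ell}$, where $\ell$ is the size of the largest Jordan block of $\ad X$, and there is no cutoff. For the horocycle flow the order is $\nu^{-1/3}$, while general estimates based on the mixing rate give at best $\nu^{-2/3}$. If the top exponent $\la$ is positive and the diffusion is smooth, there is a cutoff at time $\la^{-1}\ln(1/\nu)$. For invariant Laplacians we locate it within a bounded window. The proof attaches to the solution a measure on the flag manifold, which cannot move unless energy is dissipated.
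\end{abstract}

\maketitle

\section{\textbf{Exposition}}

\subsection{\textbf{Introduction}}\hfill\\
Informally, an incompressible flow \textit{enhances dissipation} if it draws every scalar into filaments so thin that a diffusivity $\nu\ll1$ erases them long before the diffusive time $1/\nu$. To quantify this, consider the solution operator $P^\nu_t$ of
\begin{equation}\label{eq:AD}
\partial_t\theta=X\theta+\nu\Delta\theta ,
\end{equation}
where $X$ is a volume preserving vector field on a compact manifold, and denote by $d^\nu(t)$ its norm on the $L^2$ functions of mean zero. The \textit{dissipation time} at level $\vartheta\in(0,1)$ is
\[
\tau^\nu_\vartheta:=\inf\{t\geq0: d^\nu(t)\leq\vartheta\}.
\]
One wants to know how it grows as $\nu\to0$, and whether its leading term is independent of $\vartheta$. In the latter case $d^\nu$ falls abruptly from $1$ to $0$. This is the \textit{cutoff phenomenon} known from Markov chains \cite{Di}.

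The dissipation time was introduced for maps by Fannjiang and Wo{\l}owski \cite{FW}, who computed it for ergodic diagonalizable toral automorphisms in terms of the entropy. Fannjiang, Nonnenmacher and Wo{\l}owski \cite{FNW} obtained logarithmic bounds for Anosov maps, and singled out the constant in front of the logarithm, when it exists, as the dissipation rate constant. For flows, Constantin, Kiselev, Ryzhik and Zlato\v{s} \cite{CKRZ} characterized the property $\nu\tau^\nu_\vartheta\to0$. Feng and Iyer \cite{FI} and Coti Zelati, Delgadino and Elgindi \cite{CDE} made this quantitative: mixing at rate $t^{-p}$ gives $\tau^\nu_\vartheta\lesssim\nu^{-2/(2+p)}$, and exponential mixing gives $\tau^\nu_\vartheta\lesssim\ln^2(1/\nu)$. Sharp powers of $\nu$ are known for shear flows, which are not mixing, see for instance \cite{BC,ABN}. The order $\ln(1/\nu)$ is known for several random or time-periodic flows \cite{BBP,ELM,ACF,Me}. For contact Anosov flows it is due to Tao and Zworski \cite{TZ}, who prove
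\begin{equation}\label{eq:TZ}
d^\nu(t)\leq C\nu^{-K}e^{-\beta t}
\end{equation}
with an unspecified exponent $K$.

These results leave the dissipation time undetermined for the classical examples of mixing flows. For the horocycle flow, the mixing exponent in Ratner's estimates \cite{Ra} is at most $1$, so the upper bound of \cite{FI,CDE} is at best $\nu^{-2/3}$. The lower bound obtained by following a fixed smooth datum is $\nu^{-1/5}$. For geodesic flows of locally symmetric spaces, \eqref{eq:TZ} gives neither the dissipation rate constant nor a cutoff. This article settles both questions, together with their analogues for all homogeneous flows on compact irreducible semisimple quotients. There are two obstacles.
\begin{enumerate}
\item[(a)] The datum that survives longest depends on $\nu$ and is far from smooth. Mixing estimates in Sobolev norms do not identify it.
\item[(b)] A general diffusion does not respect the decomposition of $L^2$ into irreducible representations. Moreover, a small loss of energy does not by itself show that the solution is close in $L^2$ to a transported one.
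\end{enumerate}
We deal with (a) by a change of frame along an $\mathfrak{sl}_2$-triple. It extends the usual renormalization of the horocycle flow by the geodesic flow, see for instance \cite{FF}. For (b) we replace the solution by a measure on the flag manifold. If little energy is lost, this measure sits near the fixed points of one unipotent subgroup at an early time, and near those of another at a late time. The two fixed point sets are disjoint, and an energy estimate shows that the measure cannot pass from one to the other.

Three ingredients of this argument are classical. The passage to the regular representation through tensor powers goes back to Cowling \cite{Co}, see also \cite{HT,Ne}. The use of measures on the flag manifold to exclude almost invariant vectors follows Furstenberg \cite{Fu} and Shalom \cite{Sh}. The polynomial behavior of unipotent orbits is used as in the theory of nondivergence, see \cite{KM}.

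The following table compares the settings and the results.
\begin{center}
\begin{footnotesize}
\begin{tabular}{|l||l|l|l|l|}
\hline
 & \cite{FW} & \cite{FI,CDE} & \cite{TZ} & \textbf{this article}\\
\hline\hline
\textbf{Dynamics} & toral & flows with a & contact Anosov & homogeneous flows on\\
 & automorphisms & mixing rate & flows & semisimple quotients\\
\hline
\textbf{Horocycle flow} & not covered & at best $\lesssim\nu^{-2/3}$ & not covered & $\asymp\nu^{-1/3}$\\
\hline
\textbf{Locally symmetric} & not covered & $\lesssim\ln^2(1/\nu)$ & $\lesssim\ln(1/\nu)$ & $\la^{-1}\ln(1/\nu)+O(1)$\\
\textbf{geodesic flow} & & & & \\
\hline
\textbf{Method} & Fourier series & frequency & resonances & energy and\\
 & & splitting & & flag manifold\\
\hline
\end{tabular}
\end{footnotesize}
\end{center}

The rest of this section contains the setting, the main results, examples, and the reduction of the theorems to Propositions~\ref{p:slow}--\ref{p:smooth}. These are proved in Section~\ref{s:local}. The linear algebra behind the change of frame is in Appendix~\ref{s:app}.

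\subsection{\textbf{The setting and the main results}}

\subsubsection{\textbf{The deterministic dynamics}}

\begin{hyp}[Phase space]\label{h:space}
$G$ is a connected semisimple real Lie group with finite center and without compact factors, and $\Gamma\subset G$ is an irreducible cocompact lattice.
\end{hyp}

Irreducibility is automatic if $G$ is simple. We equip $M=\Gamma\backslash G$ with its invariant probability measure. Let $\hH$ be the space of real $L^2$ functions of mean zero on $M$, with norm $\|\cdot\|$, and put $(\pi(g)\theta)(x)=\theta(xg)$. An element $Y$ of the Lie algebra $\fg$ acts as the skew-adjoint vector field $Y\theta=\frac{\ud}{\ud s}\pi(e^{sY})\theta|_{s=0}$, and
\begin{equation}\label{eq:conj}
Y\pi(g)=\pi(g)\,(\Ad(g^{-1})Y).
\end{equation}
We call $Y$ nilpotent if $\ad Y$ is, and we write $\kappa$ for the Killing form. Fix a Euclidean norm on $\fg$ with orthonormal basis $(Y_i)$, and put $\nabla\theta=(Y_i\theta)_i$.

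Fix any $X\in\fg$. Let $\la\geq0$ be the largest real part of an eigenvalue of $\ad X$. It is the top Lyapunov exponent of the flow $x\mapsto xe^{tX}$. Let $\ell\geq 1$ be the size of the largest Jordan block of $\ad X$ among the eigenvalues with real part $\la$, and set
\[
q:=\ell-1,\qquad \Phi(t):=\int_0^t\|\Ad e^{sX}\|\,\ud s .
\]
We denote by $V_\pm\subset\fg$ the sum of the generalized eigenspaces with real part $\pm\la$.

We need one result from representation theory. Under Hypothesis~\ref{h:space}, $\pi$ has a strong spectral gap: for some $p<\infty$, the matrix coefficients of a dense set of vectors belong to $L^p(G)$. See \cite{Co} for simple groups and \cite{KS} for the general case. For an integer $k\geq p/2$ the tensor power $\pi^{\otimes k}$ is then contained in a multiple of the regular representation \cite[Chapter~V]{HT}. In other words, there are a separable Hilbert space $\wW$ and a linear isometry
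\begin{equation}\label{eq:SG}
\iota:\hH^{\otimes k}\to L^2(G;\wW)\quad\text{with}\quad \iota(\pi^{\otimes k}(h)w)(g)=(\iota w)(gh),\qquad g,h\in G.
\end{equation}
We fix $k$ and $\iota$.

\subsubsection{\textbf{The diffusion}}

\begin{hyp}[Ellipticity]\label{h:ell}
$\Delta=\sum_{i,j}Y_i\,a_{ij}\,Y_j$, where $a$ is a measurable function from $M$ to the symmetric matrices with $\Lambda^{-1}I\leq a\leq\Lambda I$ for some $\Lambda\geq1$.
\end{hyp}

This includes the Laplacian of any Riemannian metric on $M$, with the divergence taken with respect to the invariant measure. Constant matrices $a$ give the \textit{invariant Laplacians}. Put $\eE(\theta,\eta)=\int_Ma\nabla\theta\cdot\nabla\eta$. Equation \eqref{eq:AD} generates a contraction semigroup $P_t=P_t^\nu$ on $\hH$, whose adjoint $P_t^*$ is the semigroup of $-X$. The solution $\theta(t)=P_tf$ satisfies
\begin{equation}\label{eq:energy}
\|f\|^2-\|\theta(T)\|^2=2\nu\int_0^T\eE(\theta,\theta)\,\ud t .
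\end{equation}
The function $d^\nu(t)=\|P_t\|$ is nonincreasing and submultiplicative.

Throughout, $c$ and $C$ are positive constants that may change from line to line. They may depend on $G$, $\Gamma$, $X$ and $a$, but never on $\nu$, on time or on the datum. We write $A\asymp B$ for $cB\leq A\leq CB$.

\subsubsection{\textbf{The main results: the energy law (Thm.~\ref{t:law}) and the cutoff (Thms.~\ref{t:cut} and \ref{t:win})}}

\begin{thm}[The energy law]\label{t:law}
Assume Hypotheses~\ref{h:space} and \ref{h:ell}. Then for all $\nu\in(0,1]$ and $t\geq0$
\[
c\min\{1,\nu\Phi(t)\}\leq 1-d^\nu(t)\leq C\min\{1,\nu\Phi(t)\}.
\]
\end{thm}

A fixed smooth datum only gives the upper bound $C\nu\int_0^t\|\Ad e^{sX}\|^2\ud s$. The first power appears in $\Phi$ because the best datum is unmixed during the first half of $[0,t]$ and mixed again during the second half.

\begin{defn}
There is a \textbf{cutoff} at the time scale $t_\nu$ if, as $\nu\to0$, $d^\nu(st_\nu)\to1$ for every $s\in(0,1)$ and $d^\nu(st_\nu)\to0$ for every $s>1$. It has a \textbf{bounded window} if $\tau^\nu_\vartheta=t_\nu+O(1)$ for every $\vartheta\in(0,1)$.
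\end{defn}

\begin{cor}[Vanishing exponents]\label{c:zero}
Assume Hypotheses~\ref{h:space} and \ref{h:ell}, and let $\la=0$. Then
\[
d^\nu(t)\leq Ce^{-c\nu^{1/\ell}t}\qquad\text{and}\qquad \tau^\nu_\vartheta\asymp\nu^{-1/\ell}\quad\text{for each fixed }\vartheta\in(0,1).
\]
There is no cutoff at any time scale.
\end{cor}

\begin{proof}
Here $\Phi(t)\asymp t+t^\ell$. By Theorem~\ref{t:law}, $d^\nu(\nu^{-1/\ell})\leq1-c$, and submultiplicativity gives the upper bounds. The theorem also gives $d^\nu(s\nu^{-1/\ell})\geq1-Cs$ for $s\leq1$. Finally, if $d^\nu(t_\nu/2)\to1$, then $\nu\Phi(t_\nu/2)\to0$. Hence $\nu\Phi(2t_\nu)\to0$ and $d^\nu(2t_\nu)\to1$.
\end{proof}

For $\la>0$ and small $\nu$ we define
\begin{equation}\label{eq:tnu}
t_\nu:=\frac1\la\ln(1/\nu)-\frac{\ell-1}{\la}\ln\ln(1/\nu).
\end{equation}

\begin{thm}[Cutoff for smooth diffusions]\label{t:cut}
Assume Hypotheses~\ref{h:space} and \ref{h:ell}, and let $\la>0$ and $a$ be smooth. Then for all sufficiently small $\nu$
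\begin{align}
d^\nu(t_\nu-r)&\geq1-Ce^{-\la r}, &&0\leq r\leq t_\nu,\label{eq:before}\\
d^\nu\Big(t_\nu+\frac{3(\ell-1)}{\la}\ln\ln(1/\nu)+r\Big)&\leq Cr^{-1/(4k)}, &&r\geq1.\label{eq:after}
\end{align}
In particular, there is a cutoff at $\la^{-1}\ln(1/\nu)$, and it has a bounded window if $\ell=1$.
\end{thm}

\begin{thm}[Bounded window for invariant Laplacians]\label{t:win}
Assume in addition that $a$ is constant. Then there is $\beta>0$ such that for all sufficiently small $\nu$
\[
d^\nu(t_\nu+r)\leq Ce^{-\beta r},\qquad r\geq0 .
\]
In particular, the cutoff at $t_\nu$ has a bounded window for every $\ell$.
\end{thm}

\begin{rem}
For $\ell=1$, Theorem~\ref{t:win} is an estimate of the form \eqref{eq:TZ} with $K=\beta/\la$, and by \eqref{eq:before} no smaller ratio $K/\beta$ is possible. We do not optimize $\beta$. For variable coefficients and $\ell>1$, Theorem~\ref{t:law} shows that $d^\nu$ starts to drop at $t_\nu+O(1)$, but we only prove that the transition is completed within $O(\ln\ln(1/\nu))$.
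\end{rem}

\subsection{\textbf{Examples}}

\subsubsection{\textbf{Horocycle flows and other unipotent flows}}\hfill\\
Let $G=\mathrm{PSL}_2(\RR)$ and let $X\neq0$ be nilpotent. This is the horocycle flow of a compact hyperbolic surface. Since $\ad X$ is a single Jordan block of size $3$, we obtain $\tau^\nu_\vartheta\asymp\nu^{-1/3}$ for every uniformly elliptic diffusion. Unlike the mixing rate, the exponent does not depend on the spectral gap of the surface.

More generally, let $G=\mathrm{SL}_n(\RR)$ and let $X$ be a nilpotent matrix whose largest Jordan block has size $j\geq2$. Then $\ell=2j-1$ and $\tau^\nu_\vartheta\asymp\nu^{-1/(2j-1)}$.

\subsubsection{\textbf{Geodesic flows of locally symmetric spaces}}\hfill\\
Let $N=\Gamma\backslash G/K$ be a closed locally symmetric manifold of negative curvature, with minimal sectional curvature $-\la^2$. Its unit tangent bundle is $M/K_0$ for a compact subgroup $K_0$. The geodesic flow is induced by an element $X$ that commutes with $K_0$ and has $\ad X$ diagonalizable over $\RR$ with top eigenvalue $\la$.

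Any smooth metric on $M/K_0$ lifts to a $K_0$-invariant metric on $M$ for which the projection is a Riemannian submersion. The semigroup on $M/K_0$ is then the restriction of $P_t$ to $K_0$-invariant functions, so the upper bounds on $d^\nu$ remain valid. So do the lower bounds, because the datum used in Subsection~\ref{ss:slow} is $K_0$-invariant if $\psi$ is. Consequently, for every smooth metric on the unit tangent bundle,
\[
\tau^\nu_\vartheta=\la^{-1}\ln(1/\nu)+O(1).
\]
Only the largest exponent enters, also in the complex, quaternionic and octonionic cases, where there are two positive exponents. This differs from toral automorphisms, for which the constant is given by the entropy \cite{FW}.

\subsubsection{\textbf{A flow with an iterated logarithm}}\hfill\\
Let $G=\mathrm{SL}_3(\RR)$ and $X=\mathrm{diag}(1,1,-2)+E_{12}$. Then $V_+$ is spanned by $E_{13}$ and $E_{23}$, and $\la=3$, $\ell=2$. For an invariant Laplacian,
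\[
\tau^\nu_\vartheta=\tfrac13\ln(1/\nu)-\tfrac13\ln\ln(1/\nu)+O(1).
\]

\subsection{\textbf{Global steps of the proofs of Theorems~\ref{t:law}, \ref{t:cut} and \ref{t:win}}}

\subsubsection{\textbf{The moving frame}}\hfill\\
For $T\geq1$ we put
\[
\Phi_*(T):=\begin{cases}T^qe^{\la T}&\text{if }\la>0,\\ T^{q+1}&\text{if }\la=0,\end{cases}
\qquad\qquad\rho:=\nu\Phi_*(T).
\]
The next lemma is proved in Appendix~\ref{s:app}.

\begin{lem}[Renormalization]\label{l:frame}
We have $\|\Ad e^{tX}\|\asymp(1+t)^qe^{\la t}$ for $t\geq0$, so that $\Phi(T)\asymp\Phi_*(T)$ for $T\geq1$. Moreover,
\begin{equation}\label{eq:contract}
|\Ad(e^{\mp tX})Z|\leq C(1+t)^qe^{-\la t}|Z|,\qquad Z\in V_\pm,\ t\geq0 .
\end{equation}
For each $T\geq1$ there is $\gamma_0\in G$ such that, with $\gamma_t:=e^{tX}\gamma_0$ and $R_t:=\Ad(\gamma_t^{-1})$, the following statements hold.
\begin{enumerate}
\item[(i)] $\int_0^T\|R_t\|^2\,\ud t\leq C\Phi_*(T)$.
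\item[(ii)] Let $(\la,q)\neq(0,0)$. There are continuous curves $Z_\pm:[-\frac12,\frac12]\to V_\pm$ of nilpotent elements, independent of $T$, with
\[
\kappa(Z_+(\sigma),Z_-(\sigma'))=(\sigma-\sigma')^q .
\]
For $t\in[0,T]$ and $s:=T/2-t$ there are $Y_\pm(t)\in V_\pm$ with $|Y_\pm(t)|\leq C$ and
\[
R_tY_\pm(t)=T^{q/2}e^{\pm\la s}Z_\pm(s/T).
\]
\end{enumerate}
\end{lem}

By \eqref{eq:conj}, the change of frame acts on derivatives as follows:
\begin{equation}\label{eq:frame}
\theta=\pi(\gamma_t)u\quad\Longrightarrow\quad\|Y\theta\|=\|(R_tY)u\|\quad\text{for all }Y\in\fg .
\end{equation}

\subsubsection{\textbf{Key estimates}}\hfill\\
Hypotheses~\ref{h:space} and \ref{h:ell} are assumed from now on. We call a compact set $\sS\subset\fg\times\fg$ \textit{transversal} if it consists of pairs $(Z,Z')$ of nilpotent elements with $\kappa(Z,Z')\neq0$.

\begin{prop}[A slowly dissipated datum]\label{p:slow}
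For $T\geq1$ we have $1-d^\nu(T)^2\leq C\rho$. For $T\leq1$ we have $1-d^\nu(T)^2\leq C\nu T$.
\end{prop}

\begin{prop}[Uncertainty principle]\label{p:unc}
Let $\sS$ be transversal. For all $(Z,Z')\in\sS$ and all $A,B$ in the unit ball of $\hH$ with $ZA,Z'B\in\hH$,
\[
|\ip AB|^k\leq C_\sS\big(\|ZA\|^{1/2}+\|Z'B\|^{1/2}\big).
\]
\end{prop}

\begin{prop}[Unavoidable loss of energy]\label{p:loss}
Let $(\la,q)\neq(0,0)$, $T\geq4$ and $\rho\leq1$. Then $1-d^\nu(T)^2\geq c\rho$.
\end{prop}

\begin{prop}[Directional smoothing]\label{p:smooth}
Let $\la>0$, let $a$ be smooth and let $\|f\|\leq1$. There is a function $e_f:[0,\infty)\to[0,1]$ with $\int_0^\infty e_f\leq1$ such that
\[
\|ZP_tf\|^2\leq C|Z|^2\big(\nu^{-1}t^{2q}e^{-2\la t}+e_f(t)\big),\qquad Z\in V_+,\ t\geq1 .
\]
The same holds with $P_t^*$ and $V_-$ in place of $P_t$ and $V_+$.
\end{prop}

\begin{proof}[\textbf{Proof of Theorem~\ref{t:law}}]
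Note that $1-d\leq1-d^2\leq2(1-d)$ for $d\in[0,1]$. The upper bound is Proposition~\ref{p:slow}.

For the lower bound, \eqref{eq:energy} and the Poincar\'e inequality on $M$ give $d^\nu(t)\leq e^{-c\nu t}$. This suffices if $(\la,q)=(0,0)$ or $t\leq4$, since then $\Phi(t)\asymp t$. It also suffices if $t>4$ and $\nu\Phi_*(4)>1$, since then $d^\nu(t)\leq d^\nu(4)\leq1-c$. In the remaining case, let $T$ be the largest number in $[4,t]$ with $\nu\Phi_*(T)\leq1$. Then $\rho=\min\{1,\nu\Phi_*(t)\}$ and $d^\nu(t)\leq d^\nu(T)$, and Proposition~\ref{p:loss} applies.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{t:cut}}]
We have $\nu e^{\la t_\nu}=(\ln(1/\nu))^{-q}$. Hence $\nu\Phi(t_\nu-r)\leq Ce^{-\la r}$, and Theorem~\ref{t:law} gives \eqref{eq:before}.

Put $T_0=\frac1{2\la}\ln(1/\nu)+\frac q\la\ln\ln(1/\nu)$. The time in \eqref{eq:after} is $T=2T_0+r$, and
\[
\nu^{-1}\int_{T_0}^\infty t^{2q}e^{-2\la t}\,\ud t\leq C .
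\]
Let $f,h$ be unit vectors, $Z=Z_+(\frac12)$ and $Z'=Z_-(-\frac12)$. By Proposition~\ref{p:smooth},
\[
\int_{T_0}^{T_0+r}\big(\|ZP_tf\|^2+\|Z'P^*_{T-t}h\|^2\big)\,\ud t\leq C .
\]
Choose $t$ at which the integrand is at most $C/r$. Since $\ip{P_Tf}{h}=\ip{P_tf}{P^*_{T-t}h}$ and $\kappa(Z,Z')=1$, Proposition~\ref{p:unc} yields $|\ip{P_Tf}h|^k\leq Cr^{-1/4}$.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem~\ref{t:win}}]
After a change of the Euclidean structure, $\Delta=\sum_iY_i^2$. Then $P_t=\EE\,\pi(g_t)$, where
\[
\ud g_t=g_t\Big(X\,\ud t+\sqrt{2\nu}\sum_iY_i\circ\ud W^i_t\Big),\qquad g_0=e,
\]
for independent Brownian motions $W^i$. Put $r_\nu=\frac1{2\la}\ln(1/\nu)$. We first take $1\leq r\leq r_\nu$ and apply Lemma~\ref{l:frame} with $T=t_\nu-r$. For small $\nu$ we have $T\asymp\ln(1/\nu)$, and so $\rho\asymp e^{-\la r}$.

\smallskip\noindent\textbf{Step 1: the middle part of the noise is small in the moving frame.}
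The process $m_t=\gamma_T^{-1}g_te^{-tX}\gamma_T$ solves
\[
\ud m_t=m_t\sqrt{2\nu}\sum_i(R_{T-t}Y_i)\circ\ud W_t^i,\qquad m_0=e,
\]
and $g_T=\gamma_Tm_T\gamma_0^{-1}$. Thus $\Ad m_t$ solves a linear matrix equation with deterministic coefficients. By Lemma~\ref{l:frame}(i) their squared norms have integral at most $C\rho\leq C$. It\^o's isometry and Gr\"onwall's lemma give
\begin{equation}\label{eq:mT}
\EE\|\Ad m_T-I\|^2\leq C\rho\leq Ce^{-\la r}.
\end{equation}

\smallskip\noindent\textbf{Step 2: the two outer parts are smoothing.}
For unit vectors $f,h$ put $u=\pi(\gamma_0^{-1})P_rf$ and $u'=\pi(\gamma_T^{-1})P_r^*h$. As $t_\nu+r=T+2r$,
\begin{equation}\label{eq:split}
\ip{P_{t_\nu+r}f}{h}=\EE\ip{\pi(m_T)u}{u'}.
\end{equation}
By \eqref{eq:frame}, Lemma~\ref{l:frame}(ii) at $t=0$, and Proposition~\ref{p:smooth},
\[
\|Z_+(\tfrac12)u\|=(\nu/\rho)^{1/2}\|Y_+(0)P_rf\|\leq Ce^{\la r/2}\big(r^qe^{-\la r}+\nu^{1/2}\big)\leq Ce^{-\la r/4}.
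\]
The last step uses $\nu\leq e^{-2\la r}$. In the same way, with $t=T$, we get $\|Z_-(-\frac12)u'\|\leq Ce^{-\la r/4}$.

\smallskip\noindent\textbf{Step 3: conclusion.}
Fix $\varepsilon>0$ so small that the pairs $(Z,Z_-(-\frac12))$, with $Z$ nilpotent and $|Z-Z_+(\frac12)|\leq\varepsilon$, form a transversal set. By \eqref{eq:mT}, the element $Z=\Ad(m_T)Z_+(\frac12)$ is of this kind outside an event of probability at most $Ce^{-\la r}$. It satisfies $\|Z\pi(m_T)u\|=\|Z_+(\frac12)u\|$. Proposition~\ref{p:unc} and \eqref{eq:split} now give
\[
d^\nu(t_\nu+r)\leq Ce^{-\la r/(8k)},\qquad1\leq r\leq r_\nu .
\]
For $r\leq1$ this bound is trivial. Finally, $t_1:=t_\nu+r_\nu\leq3r_\nu$, and $d^\nu(t_1)\leq e^{-\la r_\nu/(16k)}$ for small $\nu$. For $t\geq t_1$, submultiplicativity gives $d^\nu(t)\leq d^\nu(t_1)^{t/(2t_1)}\leq e^{-\la t/(96k)}$. So $\beta=\la/(96k)$ is admissible.
\end{proof}

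\section{\textbf{The local results (Prop.~\ref{p:slow}--\ref{p:smooth}) in the proofs of Theorems~\ref{t:law}--\ref{t:win}}}\label{s:local}

\subsection{\textbf{A slowly dissipated datum (Proposition~\ref{p:slow})}}\label{ss:slow}

\begin{proof}[Proof of Proposition~\ref{p:slow}]
We compare with a transported solution, as in \cite{CKRZ}. Fix a smooth unit vector $\psi\in\hH$ and let $T\geq1$. The function $\theta^0(t)=\pi(\gamma_t)\psi$ solves $\partial_t\theta^0=X\theta^0$. Let $\theta(t)=P_t\theta^0(0)$. Then
\[
\frac{\ud}{\ud t}\|\theta-\theta^0\|^2=-2\nu\eE(\theta,\theta)+2\nu\eE(\theta,\theta^0)\leq-\nu\eE(\theta,\theta)+\nu\eE(\theta^0,\theta^0).
\]
We integrate and use \eqref{eq:energy}, \eqref{eq:frame} and Lemma~\ref{l:frame}(i):
\[
1-\|\theta(T)\|^2\leq2\nu\int_0^T\eE(\theta^0,\theta^0)\,\ud t\leq C\nu\|\nabla\psi\|^2\int_0^T\|R_t\|^2\,\ud t\leq C\rho .
\]
For $T\leq1$ the same computation with $\gamma_t=e^{tX}$ gives the bound $C\nu T$.
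\end{proof}

\subsection{\textbf{Measures on the flag manifold (Proposition~\ref{p:unc})}}

\subsubsection{\textbf{Fixed points of unipotent subgroups}}\hfill\\
Let $\fp_0$ be a minimal parabolic subalgebra of $\fg$ and $n=\dim\fp_0$. The flag manifold $\fF=\{\Ad(g)\fp_0:g\in G\}$ is a compact manifold on which $G$ acts smoothly. For $\fp\in\fF$, let $v_\fp$ be a unit vector spanning the line $\bigwedge^n\fp\subset\bigwedge^n\fg$. We let $\fg$ act on $\bigwedge^n\fg$ by derivations and put
\[
D_Z(\fp):=|Z\cdot v_\fp|,\qquad Z\in\fg .
\]
This function is continuous in $(Z,\fp)$, and Lipschitz in $\fp$ with constant $C|Z|$.

\begin{lem}[Separation]\label{l:sep}
If $\sS$ is transversal, there is $\eta>0$ such that $D_Z+D_{Z'}\geq3\eta$ on $\fF$ for all $(Z,Z')\in\sS$.
\end{lem}

\begin{proof}
By compactness it suffices to exclude $D_Z(\fp)=D_{Z'}(\fp)=0$. In that case $Z$ and $Z'$ normalize $\fp$, and hence belong to $\fp$. Consider the Langlands decomposition $\fp=\mathfrak m\oplus\mathfrak a\oplus\mathfrak n$, see \cite[Chapter~VII]{Kn}. An element of $\fp$ has the same $\ad$-eigenvalues as its component in $\mathfrak m\oplus\mathfrak a$. This component is semisimple, because $\fp$ is minimal. So the nilpotent elements $Z,Z'$ lie in $\mathfrak n$. But $\kappa$ vanishes on $\mathfrak n\times\mathfrak n$, which contradicts $\kappa(Z,Z')\neq0$.
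\end{proof}

\subsubsection{\textbf{The measure of a vector}}\hfill\\
For $u\in\hH$ put $F_u=\iota(u^{\otimes k})$, with $\iota$ from \eqref{eq:SG}. Let $\zeta_u$ be the image of the measure $|F_u(g)|^2\ud g$ under the map $g\mapsto\Ad(g^{-1})\fp_0$. It is a measure on $\fF$ of mass $\|u\|^{2k}$. Since $G$ is unimodular, \eqref{eq:SG} gives
\begin{equation}\label{eq:equiv}
\zeta_{\pi(h)u}=h_*\zeta_u,\qquad h\in G.
\end{equation}

\begin{lem}[Concentration]\label{l:conc}
Let $Z$ be nilpotent, $\|u\|\leq1$ and $Zu\in\hH$. Then
\[
\zeta_u\{D_Z\geq\eta\}\leq C\eta^{-1}\|Zu\|\qquad\text{for all }\eta>0 .
\]
\end{lem}

\begin{proof}
We may assume $Z\neq0$. Fix $g\in G$, let $\fp=\Ad(g^{-1})\fp_0$, and put $v(s)=e^{-sZ}\cdot v_\fp$. Then
\[
D_Z\big(\Ad((ge^{sZ})^{-1})\fp_0\big)=|v'(s)|/|v(s)| .
\]
The coordinates of $v(s)$ in an orthonormal basis are polynomials of degree at most $N:=\dim\bigwedge^n\fg$. If $|v'(s)|\geq\eta|v(s)|$, then some nonzero coordinate $Q$ satisfies $|Q'(s)|\geq\eta|Q(s)|$. Since $Q'/Q=\sum_j(s-z_j)^{-1}$, the point $s$ is within $N/\eta$ of a complex root $z_j$ of $Q$. Hence the set $S_g=\{s:|v'(s)|\geq\eta|v(s)|\}$ has length at most $2N^3/\eta$.

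The subgroup $U=e^{\RR Z}$ is closed and isomorphic to $\RR$. So Haar measure disintegrates into $\ud s$ on the cosets $gU$ and an invariant measure on $G/U$. By the product rule, $\|F_u\|\leq1$ and $\|ZF_u\|\leq k\|Zu\|$. For almost every coset, the function $F(s)=F_u(ge^{sZ})$ therefore lies in $H^1(\RR;\wW)$, and
\[
\int_{S_g}|F|^2\,\ud s\leq\frac{2N^3}\eta\sup_s|F(s)|^2\leq\frac{2N^3}\eta\|F\|_{L^2(\RR)}\|F'\|_{L^2(\RR)} .
\]
Integration over $G/U$ and the Cauchy--Schwarz inequality finish the proof.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:unc}]
We have $\ip AB^k=\int_G\ip{F_A(g)}{F_B(g)}\,\ud g$. By Lemma~\ref{l:sep}, every point of $\fF$ satisfies $D_Z\geq\eta$ or $D_{Z'}\geq\eta$. Splitting the integral accordingly, we find
\[
|\ip AB|^k\leq\zeta_A\{D_Z\geq\eta\}^{1/2}+\zeta_B\{D_{Z'}\geq\eta\}^{1/2}.
\]
Now apply Lemma~\ref{l:conc}.
\end{proof}

\subsection{\textbf{The loss of energy (Proposition~\ref{p:loss})}}\hfill\\
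It is enough to treat unit vectors $f$ in the domain of the generator, since they are dense in the unit sphere. Then $\theta(t)=P_tf$ is continuously differentiable in $\hH$ and continuous in $H^1$. Put
\[
u(t):=\pi(\gamma_t^{-1})\theta(t),\qquad\delta:=1-\|\theta(T)\|^2 .
\]
By \eqref{eq:AD} and \eqref{eq:energy},
\begin{equation}\label{eq:u}
u'(t)=\nu\,\pi(\gamma_t^{-1})\Delta\theta(t),\qquad\nu\int_0^T\|\nabla\theta\|^2\,\ud t\leq C\delta .
\end{equation}

\subsubsection{\textbf{Step 1: The measure moves only if energy is lost}}\hfill\\
For a function $\varphi$ on $\fF$, let $\|\varphi\|_{\mathrm{Lip}}$ be the sum of its supremum norm and its Lipschitz constant. Put $J_\varphi(u)=\int\varphi\,\ud\zeta_u$.

\begin{lem}\label{l:move}
For $t,t'\in[0,T]$,
\[
|J_\varphi(u(t))-J_\varphi(u(t'))|\leq C\|\varphi\|_{\mathrm{Lip}}\big(\delta+\sqrt{\rho\delta}\,\big).
\]
\end{lem}

\begin{proof}
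$J_\varphi$ is the restriction to the diagonal of a $2k$-linear form on $\hH$ of norm at most $\|\varphi\|_\infty$. Its gradient $\Psi_\varphi(u)\in\hH$ is linear in $\varphi$. For $u,w$ in the unit ball it satisfies
\[
\|\Psi_\varphi(u)\|\leq2k\|\varphi\|_\infty,\qquad\|\Psi_\varphi(u)-\Psi_\varphi(w)\|\leq4k^2\|\varphi\|_\infty\|u-w\| .
\]
By \eqref{eq:equiv} we have $J_\varphi(\pi(h)u)=J_{\varphi\circ h}(u)$. Differentiating in $u$ gives $\pi(h)\Psi_\varphi(u)=\Psi_{\varphi\circ h^{-1}}(\pi(h)u)$. Therefore
\[
\|\pi(h)\Psi_\varphi(u)-\Psi_\varphi(u)\|\leq C\|\varphi\|_\infty\|\pi(h)u-u\|+C\|\varphi\circ h^{-1}-\varphi\|_\infty .
\]
Take $h=e^{sY}$, divide by $|s|$ and let $s\to0$. For $u\in H^1$ this shows that $\Psi_\varphi(u)\in H^1$, with
\begin{equation}\label{eq:Psi}
\|Y\Psi_\varphi(u)\|\leq C\|\varphi\|_{\mathrm{Lip}}\big(\|Yu\|+|Y|\big),\qquad Y\in\fg .
\end{equation}
Now put $\xi(t)=\pi(\gamma_t)\Psi_\varphi(u(t))$. We apply \eqref{eq:frame} to $\xi$, then \eqref{eq:Psi} with $Y=R_tY_i$, and then \eqref{eq:frame} to $\theta$. The result is
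\[
\|\nabla\xi(t)\|\leq C\|\varphi\|_{\mathrm{Lip}}\big(\|\nabla\theta(t)\|+\|R_t\|\big).
\]
By \eqref{eq:u}, $\frac{\ud}{\ud t}J_\varphi(u(t))=-\nu\eE(\xi,\theta)$. Hence
\[
\Big|\frac{\ud}{\ud t}J_\varphi(u(t))\Big|\leq C\|\varphi\|_{\mathrm{Lip}}\,\nu\big(\|\nabla\theta\|^2+\|R_t\|\,\|\nabla\theta\|\big).
\]
The claim follows from the Cauchy--Schwarz inequality in $t$, \eqref{eq:u} and Lemma~\ref{l:frame}(i).
\end{proof}

\subsubsection{\textbf{Step 2: The measure has to move}}

\begin{proof}[Proof of Proposition~\ref{p:loss}]
Let $L=1$ if $\la>0$ and $L=T/4$ if $\la=0$. By \eqref{eq:u} there are times $t_+\in[0,L]$ and $t_-\in[T-L,T]$ with
\[
\|\nabla\theta(t_\pm)\|^2\leq\frac{C\delta}{\nu L}.
\]
Put $s_\pm=T/2-t_\pm$, $Z=Z_+(s_+/T)$ and $Z'=Z_-(s_-/T)$. Since $T\geq4$, we have $\pm s_\pm/T\in[\frac14,\frac12]$. By Lemma~\ref{l:frame}(ii), the pair $(Z,Z')$ thus lies in a fixed transversal set. Let $\eta$ be the corresponding constant of Lemma~\ref{l:sep}.

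In both cases $LT^qe^{\pm2\la s_\pm}\geq c\Phi_*(T)$. So \eqref{eq:frame} and Lemma~\ref{l:frame}(ii) give
\begin{equation}\label{eq:small}
\|Zu(t_+)\|^2+\|Z'u(t_-)\|^2\leq C\delta/\rho .
\end{equation}
Consider $\varphi=\min\{1,\max\{0,D_Z/\eta-1\}\}$, for which $\|\varphi\|_{\mathrm{Lip}}\leq C$. It vanishes on $\{D_Z\leq\eta\}$. By Lemma~\ref{l:sep} it equals $1$ on $\{D_{Z'}<\eta\}$. The measure $\zeta_{u(t_-)}$ has mass at least $(1-\delta)^k$. Lemma~\ref{l:conc} and \eqref{eq:small} therefore imply
\[
J_\varphi(u(t_+))\leq C\sqrt{\delta/\rho},\qquad J_\varphi(u(t_-))\geq(1-\delta)^k-C\sqrt{\delta/\rho}.
\]
Together with Lemma~\ref{l:move}, and since $\delta,\rho\leq1$, we obtain
\[
(1-\delta)^k\leq C\big(\delta+\sqrt{\rho\delta}+\sqrt{\delta/\rho}\,\big)\leq C\sqrt{\delta/\rho}.
\]
Either $\delta\geq\frac12$, or the left-hand side is at least $2^{-k}$. In both cases $\delta\geq c\rho$.
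\end{proof}

\subsection{\textbf{Directional smoothing (Proposition~\ref{p:smooth})}}

\begin{proof}[Proof of Proposition~\ref{p:smooth}]
The solution $\theta(s)=P_sf$ is smooth for $s>0$. Fix $t\geq1$ and $Z\in V_+$. Put $Z_s=\Ad(e^{(s-t)X})Z$ and $w(s)=Z_s\theta(s)$. Since $\frac{\ud}{\ud s}Z_s=[X,Z_s]$,
\[
\partial_sw=Xw+\nu\Delta w+\nu[Z_s,\Delta]\theta .
\]
Each $[Z_s,Y_i]$ is a combination of the $Y_j$ with coefficients that are constant on $M$ and of size at most $C|Z_s|$. Hence $[Z_s,\Delta]=\sum_{i,j}Y_ib_{ij}Y_j$ with $|b_{ij}|\leq C|Z_s|\,\|a\|_{C^1}$. Testing the equation with $w$ gives
\[
\frac{\ud}{\ud s}\|w\|^2\leq-2\nu\Lambda^{-1}\|\nabla w\|^2+C\nu|Z_s|\,\|\nabla\theta\|\,\|\nabla w\|\leq C\nu|Z_s|^2\|\nabla\theta\|^2 .
\]
By \eqref{eq:contract}, $|Z_s|^2\leq C|Z|^2\omega(t-s)$ for $s\leq t$, where $\omega(r)=(1+r)^{2q}e^{-2\la r}$. By \eqref{eq:energy}, $\nu\int_0^\infty\|\nabla\theta\|^2\ud s\leq C$. In particular, there is $s_0\in(0,1)$ with $\|\nabla\theta(s_0)\|^2\leq C/\nu$. Integrating from $s_0$ to $t$, we find
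\[
\|Z\theta(t)\|^2\leq C|Z|^2\Big(\nu^{-1}t^{2q}e^{-2\la t}+\nu\int_0^t\omega(t-s)\|\nabla\theta(s)\|^2\,\ud s\Big).
\]
The kernel $\omega$ is bounded and integrable. So the last term is bounded and integrable in $t$, uniformly in $\nu$ and $f$, and we may take a small constant multiple of it as $e_f(t)$. Replacing $X$ by $-X$ gives the statement for $P_t^*$.
\end{proof}

\appendix

\section{\textbf{The deterministic dynamics}}\label{s:app}

\begin{proof}[Proof of Lemma~\ref{l:frame}]
Let $X=X_e+X_h+X_n$ be the real Jordan decomposition in $\fg$. The three parts commute, the group $\Ad(e^{\RR X_e})$ is bounded, $\ad X_h$ is diagonalizable over $\RR$, and $X_n$ is nilpotent. The centralizer of $X_e+X_h$ is reductive, contains $X_n$, and commutes with both $X_e$ and $X_h$. If $X_n\neq0$, the Jacobson--Morozov theorem \cite[Chapter~X]{Kn} provides an $\mathfrak{sl}_2$-triple in this centralizer that contains $X_n$ and an element $H$ with $[H,X_n]=2X_n$. If $X_n=0$, we put $H=0$.

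Let $\fg_{\mu,j}$ be the joint eigenspace of $\ad X_h$ and $\ad H$ for the eigenvalues $\mu\in[-\la,\la]$ and $j\in\mathbb Z$. These spaces are invariant under $\ad X_e$. The Killing form pairs $\fg_{\mu,j}$ nondegenerately with $\fg_{-\mu,-j}$, and it makes $\fg_{\mu,j}$ orthogonal to all other joint eigenspaces. The spaces $V_\pm=\bigoplus_j\fg_{\pm\la,j}$ are mutually dual $\mathfrak{sl}_2$-modules. By the definition of $\ell$, their highest weight is $q$. In particular,
\begin{equation}\label{eq:iso}
(\ad X_n)^q:\fg_{\la,-q}\to\fg_{\la,q}\quad\text{is an isomorphism of nonzero spaces.}
\end{equation}
The estimate of $\|\Ad e^{tX}\|$ and \eqref{eq:contract} follow from $e^{tX}=e^{tX_e}e^{tX_h}e^{tX_n}$.

Put $b=\exp(-\frac12\ln(T)H)$ and $\gamma_0=e^{-TX/2}b^{-1}$. Then $\Ad b$ acts on $\fg_{\mu,j}$ as multiplication by $T^{-j/2}$. With $s=T/2-t$ we obtain
\begin{equation}\label{eq:R}
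R_t=\Ad(be^{sX})=\Ad(e^{(s/T)X_n})\,\Ad(e^{sX_e})\,\Ad(e^{sX_h})\,\Ad b .
\end{equation}

\noindent\textit{Proof of item} (i). For $|s|\leq T/2$ the first two factors in \eqref{eq:R} are bounded. Hence
\[
\int_0^T\|R_t\|^2\,\ud t\leq C\sum_{\fg_{\mu,j}\neq0}T^{-j}\int_{-T/2}^{T/2}e^{2\mu s}\,\ud s .
\]
For $|\mu|=\la$ we have $-j\leq q$, so the corresponding terms are at most $C\Phi_*(T)$. The terms with $|\mu|<\la$ grow at a smaller exponential rate and obey the same bound.

\smallskip\noindent\textit{Proof of item} (ii). By \eqref{eq:iso} and duality there are $z_\pm\in\fg_{\pm\la,-q}$ with $\kappa((\ad X_n)^qz_+,z_-)=q!$. Since $(\la,q)\neq(0,0)$, each of them is an eigenvector of $\ad X_h$ or of $\ad H$ with a nonzero eigenvalue, and is therefore nilpotent. Define
\[
Z_\pm(\sigma)=\Ad(e^{\sigma X_n})z_\pm,\qquad Y_\pm(t)=\Ad(e^{-sX_e})z_\pm .
\]
The formula for $R_tY_\pm(t)$ is immediate from \eqref{eq:R}. Finally,
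\[
\kappa(Z_+(\sigma),Z_-(\sigma'))=\sum_{i=0}^q\frac{(\sigma-\sigma')^i}{i!}\,\kappa\big((\ad X_n)^iz_+,z_-\big)=(\sigma-\sigma')^q,
\]
because $(\ad X_n)^iz_+\in\fg_{\la,2i-q}$ is orthogonal to $z_-$ unless $i=q$.
\end{proof}

\end{document}
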